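\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\B}{\mathcal B}
\newcommand{\ee}{\mathbf e}

\title{Uniqueness and nondegeneracy of positive solutions of the Choquard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Choquard equation $-\Delta u+u=(|x|^{\alpha-d}*u^p)u^{p-1}$ has exactly one positive solution in $H^1(\R^d)$ up to translations, and that this solution is nondegenerate. The result holds in every dimension, for every $0<\alpha<d$ and every subcritical $p\ge2$. We compare one solution with the dilations of another and show that their quotient stays increasing. The nonlocal term is controlled by applying Chebyshev's inequality to spherical averages of the potential, an idea taken from work of Fetecau, Park and Vaidya on free energies on the sphere. The ranges $\alpha>2$ and $\alpha\le2$ need different arguments. The method also gives uniqueness of equilibria for diffusion-aggregation energies whose attraction is less singular than the Newtonian one.
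\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

The subject of this paper is the energy quotient
\begin{equation}
\label{eqn:energy}
S[u]=\frac{\int_{\R^d}\bigl(|\nabla u|^2+u^2\bigr)\dd x}{\bigl(\int_{\R^d}(W*|u|^p)|u|^p\dd x\bigr)^{1/p}},
\qquad W(x)=|x|^{\alpha-d},
\end{equation}
defined for nonzero $u\in H^1(\R^d)$. After multiplication by a constant, its positive critical points solve the Choquard equation
\begin{equation}
\label{eqn:choquard}
-\Delta u+u=(W*u^p)\,u^{p-1}\qquad\text{in }\R^d.
\end{equation}
Our standing assumptions are
\begin{equation}
\label{eqn:range}
d\ge1,\qquad 0<\alpha<d,\qquad p\ge2,\qquad (d-2)p<d+\alpha .
\end{equation}
The last condition says that the problem is subcritical.

For $d=3$ and $\alpha=p=2$, equation \eqref{eqn:choquard} appears in Pekar's theory of the polaron, in Choquard's model of a plasma, and as the stationary Schr\"odinger--Newton equation. In general it describes the solitary waves of Hartree-type equations. Existence, regularity and symmetry of minimizers were established in the optimal range by Moroz and Van Schaftingen \cite{MVS13}. Whether the positive solution, or even the minimizer, is unique has been a basic open question; see the survey \cite{MVS17}.

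The results known to us lie at or near special values of the parameters. For $d=3$ and $\alpha=p=2$, Lieb \cite{Lieb} proved uniqueness of the minimizer, Ma and Zhao \cite{MaZhao} extended this to all positive solutions, and nondegeneracy was obtained in \cite{Lenzmann,WeiWinter}. The case $\alpha=p=2$ in dimensions four and five is treated in \cite{CSV,Chen}. These proofs rely on Newton's theorem, which reduces the problem to ordinary differential equations. By perturbation, Xiang \cite{Xiang} reached $p$ slightly above $2$ for $d=3$ and $\alpha=2$, and Seok \cite{Seok} reached $\alpha$ close to $0$ or to $d$. The methods for the local equation \cite{Kwong} and its fractional version \cite{FLS} do not apply directly to a nonlocal nonlinearity.

We answer the question in the whole range \eqref{eqn:range}. Equation \eqref{eqn:choquard} has exactly one positive solution in $H^1(\R^d)$ up to translations (Theorem \ref{thm:unique}), and the kernel of its linearization consists of the translation modes (Theorem \ref{thm:nondeg}). No minimality or Morse index assumption is made. Minimizers also exist for $1+\alpha/d<p<2$, and we do not settle that range; see Remark \ref{rmk:psmall}.

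Our starting point is the analysis by Fetecau, Park and Vaidya \cite{FPV} of a diffusion-aggregation energy on the sphere. They use homogeneity to eliminate the interaction strength, so that uniqueness of equilibria becomes the monotonicity of a quotient of integrals
\begin{equation}
\label{eqn:legendre}
\int_0^\pi(\xi+\cos\theta)^q\sin^{j}\theta\dd\theta .
\end{equation}
They prove this monotonicity with an integral representation of Legendre functions and Chebyshev's inequality \cite[Appendix A]{FPV}. The averages of $W$ over spheres are integrals of the form \eqref{eqn:legendre} with $q<0$. The sign alternative of \cite{FPV}, which has only one active case for their positive exponents, switches here exactly at $\alpha=2$. In both cases it supplies what we need to show that a nondecreasing quotient of two solutions is strictly increasing. A continuity argument in a dilation parameter then finishes the proof.

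Some further ingredients have classical antecedents. The continuity argument is a form of the sliding method \cite{BN}, applied to logarithmic derivatives. Monotone quotients of radial solutions appear in \cite{KT} for local equations. For $\alpha>2$, the kernel property that we use is total positivity of order two \cite{Karlin}, which Albert \cite{Albert} used in the study of solitary waves.

The method also applies to the Euclidean counterpart of the energy in \cite{FPV}, with diffusion exponent $m>1$ and attraction $|x|^k/k$. Uniqueness of its equilibria is known for $k\ge1$ by displacement convexity \cite{McCann}, for $m\ge2$ \cite{DYY}, and, in the diffusion-dominated regime, for $-d<k\le2-d$ \cite{CCH,CGHMV}. Theorem \ref{thm:aggr} covers the range $2-d<k<1$, $1<m<2$ left by these works, in every dimension $d\ge2$.

\medskip
{\em Summary.} Section \ref{sect:cp} collects the properties of positive solutions. Section \ref{sect:averages} contains the inequalities for the potential, first for $\alpha>2$ and then for $\alpha\le2$. Uniqueness is proved in Section \ref{sect:unique} and nondegeneracy in Section \ref{sect:nondeg}. Section \ref{sect:aggr} treats the diffusion-aggregation energy. The computation with Legendre integrals and two standard reflection arguments are in the appendices.

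\section{Critical points of the energy}
\label{sect:cp}

We identify a radial function with its profile in $r=|x|$, and write $B_r$ for the open ball of radius $r$ about the origin. Given a unit vector $\ee$ and $t\in\R$, we let $\Sigma_t=\{x\cdot\ee>t\}$ and denote by $x^t$ the reflection of $x$ in $\partial\Sigma_t$. Note that
\begin{equation}
\label{eqn:reflect}
W(x-y)>W(x-y^t)\qquad\text{for }x,y\in\Sigma_t .
\end{equation}

\begin{lemma}
\label{lem:potential}
If $f\in L^1\cap L^\infty$, then $W*f$ is continuous and tends to $0$ at infinity. If in addition $f$ is nonzero, nonnegative, radial and nonincreasing, then $W*f$ is strictly decreasing.
\end{lemma}

\begin{proof}
The first claim holds because $W\in L^{q_1}+L^{q_2}$ for some $1<q_1<q_2<\infty$. For $0\le r_1<r_2$ and $t=(r_1+r_2)/2$,
\[
W*f(r_1)-W*f(r_2)=\int_{\Sigma_t}\bigl(W(r_2\ee-y)-W(r_2\ee-y^t)\bigr)\bigl(f(y^t)-f(y)\bigr)\dd y .
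\]
The first factor is positive and the second is nonnegative. The second cannot vanish almost everywhere, since a nonzero integrable function has no two parallel hyperplanes of symmetry.
\end{proof}

By a \emph{positive solution} we mean a positive weak solution $u\in H^1(\R^d)$ of \eqref{eqn:choquard}. We use the following results of \cite[Theorems 1 and 3, Proposition 4.1]{MVS13}, valid under \eqref{eqn:range}.
\begin{enumerate}
\item The functional $S$ has a minimizer, and every minimizer is a constant multiple of a positive solution.
\item Every positive solution is smooth and belongs to $L^1$ and to $W^{2,q}$ for all $1<q<\infty$. In particular it is bounded and tends to $0$ at infinity.
\end{enumerate}
For a positive solution $u$ we write
\[
V=W*u^p,\qquad Q=Vu^{p-2},
\]
so that $-\Delta u+u=Qu$. Both $V$ and $Q$ are continuous and tend to $0$ at infinity.

\begin{lemma}
\label{lem:symmetry}
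After a translation, every positive solution is radial and nonincreasing.
\end{lemma}

\begin{proof}
This is the method of moving planes, used in \cite{MaZhao} under additional conditions on the exponents. A proof for the range \eqref{eqn:range} is given in Appendix \ref{appendix:symmetry}.
\end{proof}

From now on positive solutions are centred at the origin.

\begin{lemma}
\label{lem:h}
Let $u$ be a positive solution and $h=-u'/u$. Then $\frac{1+r}{r}h(r)$ extends to a positive continuous function on $[0,\infty]$, with value $1$ at infinity.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:potential}, $Q$ is strictly decreasing. We have
\[
r^{d-1}u'(r)=\int_0^r(1-Q)\,u\,s^{d-1}\dd s\le0 .
\]
Hence $Q(0)>1$ and $u''(0)<0$. Also, $r^{d-1}u'$ is first strictly decreasing and then strictly increasing, so it is negative for all $r>0$. It remains to show that $h\to1$. We use
\[
h'=h^2-\frac{d-1}{r}h+Q-1 .
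\]
Fix $\epsilon\in(0,1)$. There is $\delta>0$ such that, for all large $r$, $h\ge1+\epsilon$ implies $h'\ge\delta h^2$, and $h\le1-\epsilon$ implies $h'\le-\delta$. In the first case $h$ would blow up at a finite radius, and in the second it would become negative. Both are impossible.
\end{proof}

In particular, for every $\epsilon\in(0,1)$,
\begin{equation}
\label{eqn:decay}
c_\epsilon e^{-(1+\epsilon)r}\le u(r)\le C_\epsilon e^{-(1-\epsilon)r},\qquad |u'|+|u''|\le Cu .
\end{equation}

\section{Spherical averages of the potential}
\label{sect:averages}

Let $K(r,s)$ be the average of $W(r\ee-s\omega)$ over $\omega\in\mathbb S^{d-1}$. Then $K(r,s)=K(s,r)>0$, and for radial $f$,
\[
W*f(r)=\int_{\R^d}K(r,|y|)f(y)\dd y .
\]
Since $K$ is homogeneous, for $r\ne s$ we can write
\[
-\frac{r\,\partial_rK(r,s)}{K(r,s)}=\Lambda(r/s).
\]

\begin{lemma}
\label{lem:kernel}
\leavevmode
\begin{enumerate}
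\item If $2<\alpha<d$, then $K$ is continuous on $(0,\infty)^2$, and $\Lambda$ is strictly increasing on $(0,\infty)\setminus\{1\}$ with values in $(0,d-\alpha)$.
\item If $\alpha\le2$, then $K(r,s)$ is nondecreasing in $r$ for $0\le r<s$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{appendix:kernel}, where we adapt the argument of \cite[Lemma A.1]{FPV}.
\end{proof}

We recall Chebyshev's inequality. Let $\zeta$ be a finite positive measure on an interval, and let $F$, $G$ and $FG$ be integrable. If $F$ and $G$ are monotone in the same direction, then
\begin{equation}
\label{eqn:cheb}
\int FG\dd\zeta\int\dd\zeta\ \ge\ \int F\dd\zeta\int G\dd\zeta .
\end{equation}
The inequality is reversed if the directions are opposite. It is strict if $F$ is strictly monotone and $G$ is not constant $\zeta$-almost everywhere.

The next proposition contains all that we use about the nonlocal term in the radial problem.

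\begin{proposition}[Negative values of the potential]
\label{prop:key}
Let $f$ and $\mu$ be positive, continuous, radial and nonincreasing, with $f\in L^1$. Let $\gamma$ be continuous, radial and nondecreasing, with $f\gamma\in L^1\cap L^\infty$. Set $\phi=W*(f\gamma)$, and suppose that $\phi(r_0)<0$.
\begin{enumerate}
\item If $r_0>0$, then $\displaystyle\int_{B_{r_0}}\mu\,\bigl(\phi-\phi(r_0)\bigr)\dd x<0$.
\item If $r_0=0$, then $\phi(r)>\phi(0)$ for all small $r>0$.
\end{enumerate}
\end{proposition}

We prove it separately in the two ranges of $\alpha$.

\subsection{Case $2<\alpha<d$}
Write $V_f=W*f$. For $0<r_1<r_2$, Lemma \ref{lem:kernel} shows that
\[
\frac{K(r_2,s)}{K(r_1,s)}=\exp\Bigl(-\int_{r_1}^{r_2}\Lambda(r/s)\,\frac{\mathrm dr}{r}\Bigr)
\]
is a bounded increasing function of $s$. Apply \eqref{eqn:cheb} to this function and $\gamma$, with the measure $K(r_1,|y|)f(y)\dd y$. This gives
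\[
\phi(r_2)V_f(r_1)\ge\phi(r_1)V_f(r_2).
\]
Thus $\phi/V_f$ is nondecreasing on $[0,\infty)$. Since $\phi(r_0)<0$ and $V_f$ is strictly decreasing,
\[
\phi(r)\le\frac{\phi(r_0)}{V_f(r_0)}V_f(r)<\phi(r_0)\qquad\text{for }r<r_0 .
\]
For $r>r_0$ both inequalities are reversed. This proves (1) and (2). \qed

\subsection{Case $\alpha\le2$}
Now $\phi/V_f$ need not be monotone, which is why (1) is stated as an integral inequality. By Lemma \ref{lem:kernel}, the potential of a nonnegative radial function that vanishes in $B_R$ is nondecreasing on $[0,R]$.

Suppose first that $\gamma(R)<0$ for some $R>0$. Write
\[
\phi=W*(f\gamma_+)-W*(f\gamma_-).
\]
The function $f\gamma_+$ vanishes in $B_R$, while $f\gamma_-$ is nonzero and nonincreasing. By Lemma \ref{lem:potential}, $\phi$ is strictly increasing on $[0,R]$. This proves (1) when $\gamma(r_0)<0$. It also proves (2), because $\phi(0)<0$ forces $\gamma<0$ near the origin.

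It remains to prove (1) when $\gamma(r_0)\ge0$. Let $B=B_{r_0}$ and $\phi_1=W*(f\gamma\mathbf 1_B)$. The difference $\phi-\phi_1$ is nonnegative, and nondecreasing on $[0,r_0]$. Hence $\phi_1(r_0)<0$, and it suffices to prove (1) with $\phi_1$ in place of $\phi$. On $B$ define
\[
\mathrm d\zeta=K(r_0,|y|)f(y)\dd y,\qquad
G(y)=\frac{W*(\mu\mathbf 1_B)(y)}{K(r_0,|y|)}-\int_B\mu\dd x .
\]
The measure $\zeta$ is finite. In the quotient, the numerator is positive and decreasing by Lemma \ref{lem:potential}, and the denominator is positive and nondecreasing by Lemma \ref{lem:kernel}. So $G$ is bounded and decreasing. With $V_1=W*(f\mathbf 1_B)$, the symmetry of $W$ gives
\begin{align*}
\int_B\gamma G\dd\zeta&=\int_B\mu\,\bigl(\phi_1-\phi_1(r_0)\bigr)\dd x,\\
\int_BG\dd\zeta&=\int_B\mu\,\bigl(V_1-V_1(r_0)\bigr)\dd x>0,\\
\int_B\gamma\dd\zeta&=\phi_1(r_0)<0 .
\end{align*}
The second line is positive because $V_1$ is strictly decreasing. Since $\gamma$ and $G$ are monotone in opposite directions, Chebyshev's inequality yields
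\[
\int_B\gamma G\dd\zeta\le\frac{1}{\zeta(B)}\int_B\gamma\dd\zeta\int_BG\dd\zeta<0 .
\]
This completes the proof of Proposition \ref{prop:key}. \qed

\section{Uniqueness of the positive solution}
\label{sect:unique}

\subsection{Monotone quotients}
The following lemma will be used both for \eqref{eqn:choquard} and for its linearization.

\begin{lemma}
\label{lem:strict}
Let $u$ be a positive solution. Let $w\in C^2(\R^d)$ be radial and nondecreasing, and suppose that
\begin{equation}
\label{eqn:w}
-\nabla\cdot(u^2\nabla w)=\mu\,\Phi ,
\end{equation}
where $\mu$ is positive, continuous, radial and nonincreasing. Assume that for each $r_0\ge0$ there are a constant $c_0>0$ and a continuous nondecreasing radial function $\gamma$, with $u^p\gamma\in L^1\cap L^\infty$, such that
\begin{equation}
\label{eqn:freeze}
\Phi-W*(u^p\gamma)-c_0\quad\text{is }\le0\text{ on }[0,r_0]\text{ and }\ge0\text{ on }[r_0,\infty).
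\end{equation}
Then $w'(r)>0$ for all $r>0$, and $w''(0)>0$.
\end{lemma}

\begin{proof}
Suppose that $w'(r_0)=0$ for some $r_0>0$. Since $w'\ge0$, we also have $w''(r_0)=0$, and so $\Phi(r_0)=0$. Let $\phi=W*(u^p\gamma)$ be as in \eqref{eqn:freeze}. Then $\phi(r_0)=-c_0<0$. Integrate \eqref{eqn:w} over $B_{r_0}$ and use Proposition \ref{prop:key}(1) with $f=u^p$:
\[
0=\int_{B_{r_0}}\mu\,\Phi\dd x\le\int_{B_{r_0}}\mu\,\bigl(\phi-\phi(r_0)\bigr)\dd x<0 .
\]
This is a contradiction.

Suppose next that $w''(0)=0$. Then $\Phi(0)=0$, and \eqref{eqn:freeze} with $r_0=0$ gives $\phi(0)=-c_0<0$ and $\Phi\ge\phi-\phi(0)$. By Proposition \ref{prop:key}(2), $\Phi(r)>0$ for small $r>0$. Integrating \eqref{eqn:w} gives $w'(r)<0$ for such $r$, again a contradiction.
\end{proof}

\subsection{Comparison with dilations}
Let $u$ and $\tilde u$ be positive solutions, possibly equal, and put $h=-u'/u$ and $\tilde h=-\tilde u'/\tilde u$. For $b>0$, the function
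\[
v_b(x)=b^{-\ell}\,\tilde u(x/b),\qquad \ell=\frac{2+\alpha}{2(p-1)},
\]
satisfies
\begin{equation}
\label{eqn:vb}
-\Delta v_b+b^{-2}v_b=(W*v_b^p)\,v_b^{p-1}.
\end{equation}

\begin{proposition}[Ordering of dilations]
\label{prop:slide}
For every $b\ge1$, the quotient $v_b/u$ is nondecreasing.
\end{proposition}

\begin{proof}
Let $w=v_b/u$, and define
\[
\Theta(b,r)=\frac{1+r}{r}\,\frac{w'(r)}{w(r)}=\frac{1+r}{r}\Bigl(h(r)-\frac1b\,\tilde h(r/b)\Bigr).
\]
By Lemma \ref{lem:h}, $\Theta$ extends continuously to $[1,\infty)\times[0,\infty]$, with
\[
\Theta(b,0)=\frac{w''(0)}{w(0)},\qquad \Theta(b,\infty)=1-\frac1b .
\]
Hence $\Theta_*(b)=\min_{r\in[0,\infty]}\Theta(b,r)$ is continuous. The same lemma gives $h(r)\ge cr/(1+r)$ and $\tilde h(r)\le Cr/(1+r)$ with $c,C>0$. Therefore $\Theta_*(b)\ge c-C/b$, which is positive for large $b$.

We claim that $\Theta_*$ has no zero in $(1,\infty)$. Suppose that $b>1$ and $\Theta_*(b)=0$, so that $w$ is nondecreasing. We have $\nabla\cdot(u^2\nabla w)=u\Delta v_b-v_b\Delta u$. By \eqref{eqn:choquard} and \eqref{eqn:vb}, equation \eqref{eqn:w} holds with
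\begin{equation}
\label{eqn:Phi}
\mu=u^{p-1}v_b,\qquad \Phi=w^{p-2}\,W*(u^pw^p)-W*u^p+(1-b^{-2})\,u^{2-p}.
\end{equation}
The function $\mu$ is decreasing. Since $p\ge2$, the coefficients $w^{p-2}$ and $u^{2-p}$ are nondecreasing. Replacing them by their values at $r_0$ shows that \eqref{eqn:freeze} holds with
\[
\gamma=w(r_0)^{p-2}w^p-1,\qquad c_0=(1-b^{-2})\,u(r_0)^{2-p}>0 .
\]
Here $u^p\gamma=w(r_0)^{p-2}v_b^p-u^p$ is bounded and integrable. Lemma \ref{lem:strict} gives $\Theta(b,r)>0$ for $0\le r<\infty$. As $\Theta(b,\infty)>0$ too, we get $\Theta_*(b)>0$, a contradiction.

It follows that $\Theta_*>0$ on $(1,\infty)$, and by continuity $\Theta_*(1)\ge0$.
\end{proof}

\subsection{Energy minimizers}

\begin{theorem}[Uniqueness]
\label{thm:unique}
Assume \eqref{eqn:range}. Then \eqref{eqn:choquard} has exactly one positive solution in $H^1(\R^d)$, up to translations. The minimizers of \eqref{eqn:energy} are the nonzero multiples of its translates.
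\end{theorem}

\begin{proof}
Existence was recalled in Section \ref{sect:cp}. Let $u$ and $\tilde u$ be positive solutions centred at the origin. By Proposition \ref{prop:slide} with $b=1$, the quotient $\tilde u/u$ is nondecreasing. Exchanging the two solutions shows that it is also nonincreasing. So $\tilde u=Cu$ for a constant $C>0$, and \eqref{eqn:choquard} gives $C^{2p-2}=1$. The statement on minimizers follows from fact (1) in Section \ref{sect:cp}.
\end{proof}

\begin{remark}
\label{rmk:psmall}
The assumption $p\ge2$ is essential to this proof. For $p<2$, the coefficients $w^{p-2}$ and $u^{2-p}$ in \eqref{eqn:Phi} are monotone in the wrong direction. Moreover, the minimizers then decay algebraically \cite{MVS13}, so Lemma \ref{lem:h} fails. We make no claim about uniqueness in that range.
\end{remark}

\section{Nondegeneracy}
\label{sect:nondeg}

Let $u$ be the positive solution. The linearization of \eqref{eqn:choquard} at $u$ is
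\[
L\varphi=-\Delta\varphi+\varphi-(p-1)Q\varphi-p\,u^{p-1}\,W*(u^{p-1}\varphi),
\]
and $\ker L$ denotes its kernel in $H^1(\R^d)$. Differentiating \eqref{eqn:choquard} shows that $\partial_ju\in\ker L$ for $j=1,\dots,d$.

\begin{lemma}
\label{lem:nonradial}
If $\varphi\in\ker L$ is orthogonal in $L^2$ to $\partial_1u,\dots,\partial_du$, then $\varphi$ is radial.
\end{lemma}

\begin{proof}
This is a Perron--Frobenius argument, as in \cite{Lenzmann}; see Appendix \ref{appendix:nonradial}.
\end{proof}

\begin{lemma}
\label{lem:regular}
Every $\varphi\in\ker L$ is of class $C^2$ and has bounded gradient. For each $\epsilon\in(0,1)$ it satisfies $|\varphi(x)|\le C_\epsilon e^{-(1-\epsilon)|x|}$.
\end{lemma}

\begin{proof}
Suppose that $\varphi\in L^q$ with $2\le q<\infty$. Then $u^{p-1}\varphi\in L^1\cap L^q$. Since $W\in L^1+L^\infty$, we get $W*(u^{p-1}\varphi)\in L^q+L^\infty$. Thus $(1-\Delta)\varphi\in L^q$, and $\varphi\in W^{2,q}$. By Sobolev embedding and iteration this holds for all $2\le q<\infty$. So $\varphi$ and $\nabla\varphi$ are bounded and tend to $0$ at infinity.

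Now $(1-\Delta)\varphi$ is locally Lipschitz, so $\varphi\in C^2$. We also have
\[
\bigl|-\Delta\varphi+(1-(p-1)Q)\varphi\bigr|\le Cu .
\]
Since $Q\to0$, the decay follows from \eqref{eqn:decay} by comparison with a multiple of $e^{-(1-\epsilon)|x|}$ outside a large ball.
\end{proof}

\begin{theorem}[Nondegeneracy]
\label{thm:nondeg}
Assume \eqref{eqn:range}. Then $\ker L=\operatorname{span}\{\partial_1u,\dots,\partial_du\}$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:nonradial}, it suffices to show that a radial $\varphi\in\ker L$ vanishes. Take $\tilde u=u$ in \eqref{eqn:vb} and differentiate at $b=1$. This shows that $\psi=-ru'-\ell u$ satisfies $L\psi=2u$. For $t\in\R$, let
\[
w_t=\frac{\psi+t\varphi}{u}.
\]
The equation $L(uw_t)=2u$ is equivalent to
\begin{equation}
\label{eqn:linear}
\begin{gathered}
-\nabla\cdot(u^2\nabla w_t)=u^p\,\Phi_t,\\
\Phi_t=p\,W*(u^pw_t)+(p-2)Vw_t+2u^{2-p}.
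\end{gathered}
\end{equation}

{\em Behaviour at infinity.} By \eqref{eqn:decay} and Lemma \ref{lem:regular}, $u^pw_t\in L^1\cap L^\infty$, and $|w_t|\le C_{\epsilon,t}e^{\epsilon r}$ for every $\epsilon>0$. Therefore $u^{p-2}\Phi_t\to2$. Indeed, the first term tends to $0$ by Lemma \ref{lem:potential}, and the second is either absent or exponentially small. The flux $r^{d-1}u^2w_t'$ also tends to $0$. Since $h\to1$, l'H\^opital's rule gives
\[
w_t'(r)=\frac{1}{r^{d-1}u(r)^2}\int_r^\infty u^p\,\Phi_t\,s^{d-1}\dd s\longrightarrow1 .
\]
So $\frac{1+r}{r}w_t'(r)$ is continuous on $[0,\infty]$, equals $1$ at infinity, and is affine in $t$. Its minimum $\Theta_*(t)$ over $r$ is a continuous function of $t$.

{\em Continuation in $t$.} If $w_t$ is nondecreasing, then \eqref{eqn:linear} satisfies the assumptions of Lemma \ref{lem:strict} with
\[
\mu=u^p,\qquad\gamma=p\,w_t+(p-2)\,w_t(r_0),\qquad c_0=2u(r_0)^{2-p}.
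\]
Hence $\Theta_*$ never vanishes. Proposition \ref{prop:slide} with $\tilde u=u$ says that $rh(r)\ge(r/b)\,h(r/b)$ for $b\ge1$. Thus $w_0=rh-\ell$ is nondecreasing, and $\Theta_*(0)\ge0$. It follows that $\Theta_*(t)>0$ for all $t\in\R$.

{\em Conclusion.} We have $w_0'+t(\varphi/u)'>0$ on $(0,\infty)$ for every real $t$. So $\varphi/u$ is constant. Since $Lu=-(2p-2)Qu\ne0$, the constant is zero.
\end{proof}

\section{Equilibria of a diffusion-aggregation energy}
\label{sect:aggr}

In this section we replace \eqref{eqn:range} by
\begin{equation}
\label{eqn:range2}
d\ge2,\qquad 2-d<k<2,\qquad 1<m\le2 .
\end{equation}
Let $U(x)=|x|^k/k$, with $U(x)=\log|x|$ if $k=0$, and consider
\begin{equation}
\label{eqn:aggr}
E[\rho]=\frac1{m-1}\int_{\R^d}\rho^m\dd x+\frac\kappa2\int_{\R^d}(U*\rho)\,\rho\dd x,\qquad\kappa>0 .
\end{equation}
An \emph{equilibrium of strength $\kappa$} is a nonzero, continuous, compactly supported function $\rho\ge0$, radial and nonincreasing, such that
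\begin{equation}
\label{eqn:equil}
\frac{m}{m-1}\rho^{m-1}+\kappa\,U*\rho\quad\text{is constant on }\operatorname{supp}\rho .
\end{equation}
For $a,b>0$, the function $a\rho(bx)$ is then an equilibrium of strength $\kappa a^{m-2}b^{d+k}$. As in \cite{FPV}, we first disregard $\kappa$ and determine only the shape.

\subsection{Reduction to a Riesz potential}
Let $\rho$ be an equilibrium with support $\overline{B_R}$. Since $D^2U$ is locally integrable, $U*\rho\in C^2$. Define
\[
A(r)=\frac{(U*\rho)'(r)}{r},\qquad P(r)=\int_r^RsA(s)\dd s,\qquad\sigma(r)=-\frac{\rho'(r)}{r}.
\]
By \eqref{eqn:equil}, $\rho$ is a positive multiple of $P^q$ on $[0,R]$, where $q=1/(m-1)\ge1$. Hence $\rho$ is Lipschitz, $\sigma$ is bounded, and
\begin{equation}
\label{eqn:sigma}
\sigma=c\,P^{q-1}A\quad\text{on }[0,R),\qquad c>0 .
\end{equation}

Put $D=(r^2+s^2-2rs\cos\theta)^{1/2}$. Using $\nabla(U*\rho)=U*\nabla\rho$ and integrating by parts in $\theta$, we find
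\begin{align*}
(U*\rho)'(r)&=|\mathbb S^{d-2}|\int_0^R\rho'(s)\,s^{d-1}\int_0^\pi U(D)\cos\theta\,\sin^{d-2}\theta\dd\theta\dd s\\
&=\frac{|\mathbb S^{d-2}|}{d-1}\,r\int_0^R\sigma(s)\,s^{d+1}\int_0^\pi D^{k-2}\sin^d\theta\dd\theta\dd s .
\end{align*}
Set $n=d+2$ and $\alpha=d+k$, so that $2<\alpha<n$. Regarding $A$ and $\sigma$ as radial functions on $\R^n$, we have shown that
\begin{equation}
\label{eqn:lift}
A=C_d\,|x|^{\alpha-n}*\sigma,\qquad C_d>0 .
\end{equation}
Thus $A>0$, and $\sigma>0$ on $[0,R)$. Moreover,
\[
\Delta|x|^{\alpha-n}=-(n-\alpha)(\alpha-2)|x|^{\alpha-n-2}
\]
is negative and locally integrable. So $A\in C^2(\R^n)$ and $\Delta A<0$. It follows that $-A'/(rA)$ is continuous and positive on $[0,\infty)$.

Let $K$ and $\Lambda$ be as in Section \ref{sect:averages}, in dimension $n$. Differentiating \eqref{eqn:lift} gives
\begin{equation}
\label{eqn:mean}
-\frac{A'(r)}{rA(r)}=\frac{\int_0^RF_r(s)\,K(r,s)\,\sigma(s)\,s^{n-1}\dd s}{\int_0^RK(r,s)\,\sigma(s)\,s^{n-1}\dd s},\qquad r\ge0,
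\end{equation}
where
\[
F_r(s)=\frac{\Lambda(r/s)}{r^2}\quad(r>0),\qquad F_0(s)=\frac{(n-\alpha)(\alpha-2)}{n\,s^2}.
\]
By Lemma \ref{lem:kernel}, every $F_r$ is strictly decreasing in $s$.

\subsection{Energy minimizers}

\begin{theorem}[Uniqueness of equilibria]
\label{thm:aggr}
Assume \eqref{eqn:range2}. Any two equilibria $\rho$ and $\tilde\rho$ are related by $\tilde\rho(x)=a\rho(bx)$ for some $a,b>0$. If $m\ne1-k/d$, there is at most one equilibrium with given strength and given mass.
\end{theorem}

\begin{proof}
After dilating, we may assume that both supports have radius $1$. For $b\ge1$, let $A_b$, $P_b$ and $\sigma_b$ belong to the equilibrium $\tilde\rho(x/b)$. Then $A_b(r)=b^{\alpha-2}A_1(r/b)$, and
\[
\Theta(b,r)=\frac{A_b'(r)}{rA_b(r)}-\frac{A'(r)}{rA(r)}
\]
is continuous on $[1,\infty)\times[0,1]$. Its first term is $O(b^{-2})$, so $\Theta(b,\cdot)>0$ for large $b$.

Suppose that $b>1$ and $\Theta(b,\cdot)\ge0$. Then $A_b/A$ is nondecreasing on $[0,1]$. For $r<1$ this gives
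\[
P_b(r)\ge\int_r^1sA_b(s)\dd s\ge\frac{A_b(r)}{A(r)}\,P(r).
\]
Hence $P_b'/P_b\ge P'/P$, and $P_b/P$ is nondecreasing on $[0,1)$. By \eqref{eqn:sigma} and $q\ge1$, so is $\sigma_b/\sigma$.

Fix $r\in[0,1]$. By \eqref{eqn:mean}, $-A_b'/(rA_b)$ is a convex combination, with positive weights, of a mean of $F_r$ over $(0,1)$ and a mean of $F_r$ over $(1,b)$. The first mean is at most $-A'/(rA)$, by Chebyshev's inequality for $F_r$ and $\sigma_b/\sigma$. The second is strictly less than $-A'/(rA)$, because $F_r$ is strictly decreasing. Thus $\Theta(b,r)>0$.

As in Proposition \ref{prop:slide}, we conclude that $\Theta(b,\cdot)>0$ for all $b>1$, and that $\Theta(1,\cdot)\ge0$. Exchanging the two equilibria shows that $A_1/A$ is constant on $[0,1]$. Then $P_1/P$ and $\tilde\rho/\rho$ are constant on $[0,1)$, which proves the first claim.

Finally, let $\tilde\rho(x)=a\rho(bx)$ have the same strength and mass as $\rho$. Then $a^{m-2}b^{d+k}=1$ and $a=b^d$. So $b^{d(m-1)+k}=1$, and $a=b=1$ unless $m=1-k/d$.
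\end{proof}

\begin{remark}
Let $2-d<k<0$ and $m>1-k/d$. By \cite{CHMV}, the energy \eqref{eqn:aggr} has global minimizers among probability densities, and up to translation they are equilibria in the sense above. Theorem \ref{thm:aggr} shows that the minimizer is unique up to translations when $m\le2$. This complements the result of \cite{DYY} for $m\ge2$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:kernel}}
\label{appendix:kernel}

If $d=1$, then $\alpha<1$ and $2K(r,s)=(s-r)^{\alpha-1}+(s+r)^{\alpha-1}$ for $r<s$. This is nondecreasing in $r$ by convexity.

Let $d\ge2$, and put $\nu=(d-\alpha)/2$ and $t=\log(r/s)$. Then
\[
K(r,s)=c_d\,(2rs)^{-\nu}J_\nu,\qquad J_\nu=\int_0^\pi(\cosh t+\cos\theta)^{-\nu}\sin^{d-2}\theta\dd\theta .
\]
For $\alpha>1$ the integral converges at $t=0$, so $K$ is continuous by dominated convergence. For $t\ne0$,
\[
\Lambda(e^t)=\nu\Bigl(1+\sinh t\,\frac{J_{\nu+1}}{J_\nu}\Bigr).
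\]

Following \cite[Appendix A]{FPV}, write $\cosh t=\coth\beta$ with $\beta>0$. Then $|\sinh t|=1/\sinh\beta$, and $\beta$ is a strictly decreasing function of $|t|$. Substitute $e^\tau=\cosh\beta+\sinh\beta\cos\theta$, for which
\[
\sinh^2\beta\,\sin^2\theta=2e^\tau(\cosh\beta-\cosh\tau),\qquad-\beta<\tau<\beta .
\]
For every real $\eta$ this gives the Mehler--Dirichlet formula
\[
J_\eta=2^{\frac{d-1}2}(\sinh\beta)^{\eta+2-d}\int_0^\beta\cosh\Bigl(\bigl(\tfrac{d-1}2-\eta\bigr)\tau\Bigr)\,(\cosh\beta-\cosh\tau)^{\frac{d-3}2}\dd\tau .
\]
Using it with $\eta=\nu$ and $\eta=\nu+1$, we obtain
\begin{equation}
\label{eqn:Lambda}
\Lambda(e^t)=\nu\bigl(1+\operatorname{sgn}(t)\,\langle g\rangle_\beta\bigr),\qquad
g(\tau)=\frac{\cosh\frac{(\alpha-3)\tau}2}{\cosh\frac{(\alpha-1)\tau}2},
\end{equation}
where $\langle\cdot\rangle_\beta$ is the mean on $(0,\beta)$ with respect to
\[
\mathrm d\zeta_\beta=\cosh\tfrac{(\alpha-1)\tau}2\,(\cosh\beta-\cosh\tau)^{\frac{d-3}2}\dd\tau .
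\]

{\em Case $\alpha\le2$.} Here $|\alpha-3|\ge|\alpha-1|$, so $g\ge1$. By \eqref{eqn:Lambda}, $\Lambda\le0$ for $t<0$. This is statement (2).

{\em Case $2<\alpha<d$.} Now $|\alpha-3|<\alpha-1$. Since $a\tanh(a\tau)$ increases with $a\ge0$, the function $g$ is strictly decreasing, and $0<g<1$ for $\tau>0$. For $\beta_1<\beta_2$, the density of $\zeta_{\beta_1}$ with respect to $\zeta_{\beta_2}$ is
\[
\mathbf 1_{\{\tau<\beta_1\}}\Bigl(\frac{\cosh\beta_1-\cosh\tau}{\cosh\beta_2-\cosh\tau}\Bigr)^{\frac{d-3}2}.
\]
It is nonconstant, and it is nonincreasing because $d\ge3$. Chebyshev's inequality gives $\langle g\rangle_{\beta_1}>\langle g\rangle_{\beta_2}$. So $\langle g\rangle_\beta$ lies in $(0,1)$ and is strictly increasing in $|t|$. Statement (1) follows from \eqref{eqn:Lambda}. \qed

\section{Proof of Lemma \ref{lem:symmetry}}
\label{appendix:symmetry}

For a positive solution $u$, define on $H^1(\R^d)$ the bounded symmetric form
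\[
\B(y,z)=(p-1)\int Qyz\dd x+p\int u^{p-1}y\;W*(u^{p-1}z)\dd x .
\]
If $z_j\rightharpoonup0$ in $H^1$, then Rellich's theorem gives $\int Qz_j^2\to0$ and $u^{p-1}z_j\to0$ in $L^1\cap L^2$. Since $W\in L^1+L^\infty$, it follows that $\B(z_j,z_j)\to0$. Thus $z\mapsto\B(z,z)$ is sequentially weakly continuous.

Fix $\ee$. Write $u^t(x)=u(x^t)$, $V^t(x)=V(x^t)$ and $z_t=(u-u^t)_+\mathbf 1_{\Sigma_t}$, so that $z_t\in H^1$. For $x\in\Sigma_t$, by \eqref{eqn:reflect},
\begin{equation}
\label{eqn:Vt}
\begin{aligned}
(V-V^t)(x)&=\int_{\Sigma_t}\bigl(W(x-y)-W(x-y^t)\bigr)\bigl(u^p-(u^t)^p\bigr)(y)\dd y\\
&\le p\,W*(u^{p-1}z_t)(x).
\end{aligned}
\end{equation}
On $\{z_t>0\}$ we therefore have
\begin{align*}
(1-\Delta)(u-u^t)&=V\bigl(u^{p-1}-(u^t)^{p-1}\bigr)+(V-V^t)(u^t)^{p-1}\\
&\le(p-1)Qz_t+p\,u^{p-1}\,W*(u^{p-1}z_t).
\end{align*}
Testing with $z_t$ gives $\|z_t\|_{H^1}^2\le\B(z_t,z_t)$. Consequently:
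\begin{quote}
$(*)$ There is no sequence $t_j$ with $z_{t_j}\ne0$ and $\mathbf 1_{\{z_{t_j}>0\}}\to0$ almost everywhere.
\end{quote}
Indeed, the functions $z_{t_j}/\|z_{t_j}\|_{H^1}$ would converge weakly to $0$, while $\B$ would be at least $1$ on each of them.

By $(*)$, $z_t=0$ for all large $t$. Let $t_0$ be the infimum of those $t$ for which $z_s=0$ for all $s\ge t$. It is finite, because $u$ is positive and tends to $0$ at infinity. On $\Sigma_{t_0}$ we have $u\le u^{t_0}$, and then $V\le V^{t_0}$ by \eqref{eqn:Vt}. By the strong maximum principle, either $u\equiv u^{t_0}$ or $u<u^{t_0}$ throughout $\Sigma_{t_0}$.

In the second case, choose $t_j\uparrow t_0$ with $z_{t_j}\ne0$. The indicator functions of $\{z_{t_j}>0\}$ tend to $0$ at every point outside $\partial\Sigma_{t_0}$, which contradicts $(*)$. So $u$ is symmetric about $\partial\Sigma_{t_0}$ and is nonincreasing in the direction $\ee$ on $\Sigma_{t_0}$.

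After a translation, $u$ is even in each coordinate. For any $\ee$, it is then symmetric about both $\partial\Sigma_{t_0}$ and $\partial\Sigma_{-t_0}$, and integrability forces $t_0=0$. Hence $u$ is radial and nonincreasing. \qed

\section{Proof of Lemma \ref{lem:nonradial}}
\label{appendix:nonradial}

Let $\B$ be the form of Appendix \ref{appendix:symmetry}. Then $z\in\ker L$ means that $\langle z,\cdot\rangle_{H^1}=\B(z,\cdot)$. Fix $\ee$, and let $X$ be the space of functions in $H^1$ that are odd under $x\mapsto x^0$. The function $\chi=-\ee\cdot\nabla u$ belongs to $X\cap\ker L$, and it is positive on $\Sigma_0$ by Lemma \ref{lem:h}.

By weak continuity, the supremum
\[
\lambda=\sup_{z\in X\setminus\{0\}}\frac{\B(z,z)}{\|z\|_{H^1}^2}\ge1
\]
is attained. On $X$, the nonlocal part of $\B$ is an integral over $\Sigma_0\times\Sigma_0$ with kernel $2\bigl(W(x-y)-W(x-y^0)\bigr)$, which is positive by \eqref{eqn:reflect}. If $z$ changes sign in $\Sigma_0$, then replacing it by $\operatorname{sgn}(x\cdot\ee)|z|$ preserves the norm and strictly increases $\B(z,z)$. So every maximizer $z$ has one sign in $\Sigma_0$, and therefore $\B(z,\chi)\ne0$. Since
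\[
\B(z,\chi)=\lambda\langle z,\chi\rangle_{H^1}=\lambda\,\B(z,\chi),
\]
we get $\lambda=1$. Every nonzero element of $X\cap\ker L$ is thus a maximizer, and so it is not orthogonal to $\chi$ in $L^2$.

Now let $\varphi$ be as in the lemma. The function $\varphi(x)-\varphi(x^0)$ belongs to $X\cap\ker L$ and is orthogonal to $\chi$, so it vanishes. As $\ee$ was arbitrary, $\varphi$ is radial. \qed

\end{document}
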